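# Distance Labels for Any Number of Edge Faults, and Fault-Tolerant Routing with Optimal Stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fault-tolerant (FT) distance labeling and compact routing in weighted undirected $n$-vertex graphs. In earlier distance labeling schemes for general graphs, either the stretch or the label length grows polynomially with the number of faults. We show that neither has to depend on it. We also determine the optimal stretch of compact routing when the faults are unknown to the source. For every $k\ge1$ we prove the following.

- There is a randomized distance labeling scheme with labels of $\widetilde O(n^{1/k})$ bits and stretch $O(k^2)$ that tolerates **any number** of edge faults. The previous bounds for $f$ faults were $\widetilde O(n^{1/k})$ bits with stretch $O(fk)$ [Dory, Parter, 2021], and $\widetilde O(f^4n^{1/k})$ bits with stretch $O(k^4)$ [Haeupler, Long, Roeyskoe, Saranurak, 2026].
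- There is a routing scheme for $f$ unknown vertex and edge faults with stretch $O(fk)$, whose tables, labels and headers have $\mathrm{poly}(f,\log n)\cdot n^{1/k}$ bits. The previous stretch was $O(f^2k)$, for edge faults only.
- This routing stretch is optimal. In the fixed-port model, tables and labels of $n^{1/k}\ge f+\log n$ bits force stretch $\Omega(fk)$, even with randomization and unbounded headers. The previous lower bound was $\Omega(f)$.

## 1 Introduction

A labeling scheme gives each vertex and edge of a graph a short string, and answers a query from the strings of its arguments alone. A routing scheme forwards a message using its header and a small table at each vertex. Without faults, both tasks are well understood: $\widetilde O(n^{1/k})$ bits per vertex give stretch $O(k)$, and this is optimal up to the constant [TZ01, TZ05]. This paper asks how much of this tradeoff survives when parts of the graph fail.

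**Fault-Tolerant Distance Labeling.** In the model of Courcelle and Twigg [CT07], a decoder receives the labels of two vertices $s,t$ and of a set $F$ of faulty edges. It must estimate $\mathrm{dist}_{G\setminus F}(s,t)$. Dory and Parter [DP21] showed that *connectivity* in $G\setminus F$ can be decided from labels of $O(\log^3n)$ bits, however large $F$ is. Their distance labels, of $\widetilde O(n^{1/k})$ bits, are also independent of $|F|$, but have stretch $(8k-2)(|F|+1)$. They asked for a stretch that does not depend on the number of faults.

Haeupler, Long, Roeyskoe and Saranurak [HLRS26] achieved stretch $O(k^4)$, with labels of $\widetilde O(f^4n^{1/k})$ bits for $f$ faults. This moves the dependence on $f$ from the stretch to the length. For $f=\sqrt n$, for example, neither scheme has both sublinear labels and subpolynomial stretch.

**Question 1.1.** Are there compact distance labels whose length and stretch are *both* independent of the number of edge faults?

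**Fault-Tolerant Routing.** Here the source does not know $F$, and a fault is noticed only when the message arrives next to it. For $f$ edge faults, Chechik [Che11] obtained stretch $O(f^2(f+\log^2n)k)$. Dory and Parter [DP21] improved this to $O(f^2k)$ with tables of $\widetilde O(f^3n^{1/k})$ bits, and proved a lower bound of $\Omega(f)$. Unknown faults thus cost at least $f$, and small tables cost at least $k$. It was not known whether these two costs add, multiply, or combine in a worse way.

**Question 1.2.** What is the optimal stretch of compact routing with $f$ unknown faults?

### 1.1 Our Results

All graphs are undirected and simple, with $n$ vertices, $m$ edges, and positive integer lengths bounded by $W=\mathrm{poly}(n)$. The notation $\widetilde O$ hides factors polylogarithmic in $n$. High probability means $1-n^{-c}$ for any desired constant $c$. Our main result answers Question 1.1.

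**Theorem 1.3 (FT Distance Labels).** *For every integer $k\ge1$, a randomized polynomial-time algorithm assigns labels of $\widetilde O(n^{1/k})$ bits to the vertices and edges of $G$ with the following guarantee. Fix $s,t\in V$ and a set $F\subseteq E$ of any size. From the labels of $s$, $t$ and $F$, the decoder computes in time $\widetilde O((|F|+1)n^{1/k})$ a value $\delta$ such that*
$$\mathrm{dist}_{G\setminus F}(s,t)\le\delta\le O(k^2)\cdot\mathrm{dist}_{G\setminus F}(s,t).$$
*The left inequality always holds, and the right one holds with high probability.*

The probabilistic guarantee is per query, as in [DP21]. Constant $k$ gives constant stretch with labels of $n^{\varepsilon}$ bits. Taking $k=\lceil\log n\rceil$ gives stretch $O(\log^2n)$ with polylogarithmic labels.

| Reference | Stretch | Label length | Type |
|---|---|---|---|
| [DP21] | $O(fk)$ | $\widetilde O(n^{1/k})$ | randomized |
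| [HLRS26] | $O(k^4)$ | $\widetilde O(f^4n^{1/k})$ | deterministic |
| **Here** | $O(k^2)$ | $\widetilde O(n^{1/k})$ | randomized |

*Table 1: Distance labels under $f$ edge faults.*

Storing all the labels gives a distance sensitivity oracle with space $\widetilde O((m+n)n^{1/k})$, query time $\widetilde O((|F|+1)n^{1/k})$ and stretch $O(k^2)$. The earlier oracles with query time near-linear in $f$ have stretch $O(fk)$ [CLPR12] or $2^{\mathrm{poly}(k)}$ [HLS24]. The labels also give a routing scheme for known faults, with the same stretch and with tables of $\widetilde O(n^{1/k})$ bits (Theorem 4.1).

The next two theorems answer Question 1.2.

**Theorem 1.4 (FT Compact Routing).** *For all integers $f,k\ge1$, a randomized polynomial-time algorithm builds a routing scheme whose tables, labels and headers have $\mathrm{poly}(f,\log n)\cdot n^{1/k}$ bits. With high probability, the following holds simultaneously for all $F\subseteq V\cup E$ with $|F|\le f$ and all $s,t$ connected in $G\setminus F$. Given the label of $t$, and without knowing $F$, the scheme routes a message from $s$ to $t$ along a walk of length*
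$$O(k(|F|+1))\cdot\mathrm{dist}_{G\setminus F}(s,t).$$

**Theorem 1.5 (Stretch Lower Bound).** *There is a constant $c>0$ with the following property. Let $f,k\ge1$ and $n\ge2$ satisfy $n^{1/k}\ge f+\log n$. Consider a randomized fixed-port routing scheme for unweighted graphs on at most $n$ vertices, with tables and labels of at most $n^{1/k}$ bits and headers of any size. Then there are a graph, a set $F$ of at most $f$ edges, and a pair connected in $G\setminus F$, for which the scheme delivers with stretch less than $cfk$ with probability at most $1/2$. The same holds for vertex faults.*

As in [DP21], define the space of a routing scheme as the largest size of a table, label or header. Applying Theorem 1.4 with $k=\lceil2\log n/\log b\rceil$ and Theorem 1.5 with $k=\log n/\log b$ gives a tight tradeoff.

**Corollary 1.6.** *There is a constant $c'$ such that, for $(f\log n)^{c'}\le b\le n$, the optimal stretch of routing with space $b$ and $f$ unknown faults is $\Theta(f\log n/\log b)$. This holds for edge faults and for vertex faults.*

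| Reference | Faults | Stretch | Table size | Header size |
|---|---|---|---|---|
| [DP21] | edges | $O(f^2k)$ | $\widetilde O(f^3n^{1/k})$ | $\widetilde O(f^3)$ |
| **Here** | vertices and edges | $O(fk)$ | $\widetilde O(f^{O(1)}n^{1/k})$ | $\widetilde O(f^{O(1)}n^{1/k})$ |
| [DP21] | edges | $\Omega(f)$ | any | any |
| **Here** | vertices or edges | $\Omega(fk)$ | $n^{1/k}$ | any |

*Table 2: Routing with $f$ unknown faults.*

**Open Problems.** We do not know whether the stretch in Theorem 1.3 can be lowered to $O(k)$, or whether the theorem can be derandomized. In Theorem 1.4, the labels and headers are longer than those of [DP21], and the exponent of $f$ is large and not optimized. Stretch $O(fk)$ with headers of $\mathrm{poly}(f,\log n)$ bits remains open for small $k$.

### 1.2 Our Techniques

**Prices.** A tree cover connects nearby vertices through a few roots, so a few faults near the roots can destroy it. We therefore build many different families of tree covers, called *layouts*. Each layout is built for a vector of prices on the edges, in metrics that add price to length, so its routes are both short and cheap. Multiplicative weights then gives a list of layouts in which every edge is lightly loaded on average.

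This use of multiplicative weights is standard [PST95, Räc08]. Metrics that mix length with a congestion price appear in hop-constrained routing and length-constrained expanders [GHZ21, HRG22].

**Labels for Any Number of Faults.** Let $Q$ be an $x$–$y$ subpath of the shortest path in $G\setminus F$. Each layout offers a substitute for $Q$ that consists of $O(k)$ *links*, each known to $x$ or to $y$. The key property is that each link can be charged to edges of $Q$ whose total price is comparable to its own.

We turn this charging scheme into an alarm system. Every edge samples a few of the links charged to it, across all layouts, and registers itself in the labels of the edges on those links. There are then two cases.

- If $F$ spares the substitute in half of the layouts, then a few random layouts suffice to connect $x$ and $y$.
- Otherwise, with high probability some edge of $Q$ has registered with a faulty edge. The decoder learns that edge, and we split $Q$ there.

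The argument never counts the faults. As in [HLRS26], the decoder computes a shortest path in a small graph read from the labels, but no expander hierarchy is needed.

**Routing with Optimal Stretch.** The substitute above visits $O(k)$ roots and pays $O(k)$ for each. When $|F|\le f$, one root is enough. A route climbs through $O(k)$ levels of *anchors*, paying $O(1)$ per level and choosing at random among many anchors of the next level. If only a few such anchors are nearby, then every fault on the way can afford to list them all.

We protect the endpoints of $Q$ by fault-tolerant sampling [DK11], in the spirit of the safe sets of [PPP24]. This yields stretch $O(k)$ for known faults. For unknown faults we use two ideas of [DP21]: retry after each discovered fault, and store the label of a child at its siblings.

**The Lower Bound.** We give each destination $f+1$ entrances in a graph of girth $\Omega(k)$, and leave only one of them open. Trying a new entrance costs $\Omega(k)$ steps. To show that the tables cannot reveal the right one, we use the multi-instance method for lower bounds against advice; see [CGLQ20] and the references there.

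### 1.3 Additional Related Work

**Connectivity Labels.** The edge-fault labels of [DP21] were derandomized in [IEWM23, LPS25], and most recently with $O(\log^2n)$ bits [LPS26]. Under vertex faults, $\mathrm{poly}(f,\log n)$ bits suffice and $\Omega(f)$ bits are necessary [PPP24]. Hence Theorem 1.3 cannot extend to vertex faults.

**Distances and Routing under Vertex Faults.** Duan, Gu and Ren [DGR21] gave distance oracles of superquadratic size. Long [Lon26] gave oracles and labels with stretch $O(k^6)$, with label length $f^3n^{1/k}\log^{O(k)}n$. The forbidden-set routing scheme of [PPP24] uses routes of $O(fn\log n)$ hops. We know of no earlier compact routing scheme for $f$ vertex faults in general graphs whose stretch is bounded in terms of $f$ and $k$.

## 2 Preliminaries

An *element* is a vertex or an edge. We write $|Q|$ for the length of a path or an edge $Q$. A *scale* is a power of two in $[1,2nW]$. Logarithms are in base two. In the upper bounds we may assume $k=O(\log n)$. It suffices to prove them with $n^{O(1/k)}$ in place of $n^{1/k}$, since we can then multiply $k$ by a constant.

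**Routing Schemes.** We use the fixed-port model, in which the port numbers are part of the input. Tables are read-only. A vertex chooses the outgoing port and the new header using its identifier, its table, the header and the incoming port. For each of its ports, it also sees whether the edge or the neighbor has failed, and which of the two. In *forbidden-set* routing, the source is given the labels of $t$ and $F$. In *fault-tolerant* routing, it is given only the label of $t$.

**Tree Covers and Segments.** For a rooted tree $T\subseteq G$ and a vertex $v\in T$, the *segment* $\pi(v,T)$ is the path in $T$ between $v$ and the root.

**Fact 2.1 (Tree covers [AP90, Pel00]).** *Given positive edge lengths, a radius $r>0$ and an integer $k\ge1$, one can compute in polynomial time a family of rooted trees in $G$ such that:*

1. *every ball of radius $r$ is contained in the vertex set of some tree;*
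2. *every segment has length at most $2kr$;*
3. *every vertex lies in at most $\omega=O(kn^{1/k})$ trees.*

Let $\mathcal T$ be any family of rooted trees in which each vertex appears at most $\Lambda$ times. Number each tree in DFS order, and fix a heavy-path decomposition of it, as in [TZ01].

The *description* of $\pi(v,T)$ consists of the identifiers of $T$ and of both ends, the length of the segment, and the DFS number of $v$. It also lists the upper endpoint and the downward port of each of the $O(\log n)$ light edges on the segment. It has $O(\log^2n)$ bits.

The *footprint* of an element $\xi$ lists, for each tree $T\in\mathcal T$ containing $\xi$, the identifier of $T$ and the DFS interval $\{v:\xi\in\pi(v,T)\}$. It has $O(\Lambda\log n)$ bits.

**Fact 2.2.** *Given the footprints of $F$ and a list of descriptions, one can determine in near-linear time which of the segments avoid $F$. With tables of $O(\Lambda\log n)$ bits, a message that carries the description of a segment can be routed from any of its vertices to either end.*

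For the first part, sort and merge the intervals of each tree and use binary search. For the second, each vertex stores its ports to its parent and its heavy child in each tree.

**Prices.** A *price vector* on a set $X$ of size $N$ is a probability distribution $\phi$ on $X$ with $\phi(\xi)\ge1/(2N)$ for all $\xi$.

**Lemma 2.3.** *Let $C\ge1$ be an integer. Suppose that a procedure, possibly randomized, answers every price vector $\phi$ with a load vector $\ell:X\to\mathbb R_{\ge0}$ such that $\sum_\xi\phi(\xi)\ell(\xi)\le C$. Then, with $R=\mathrm{poly}(N,C)$ successive calls and polynomial additional time, one obtains answers $\ell_1,\dots,\ell_R$ such that*
$$\frac1R\sum_{\tau=1}^R\ell_\tau(\xi)\le6C\qquad\text{for every }\xi\in X.$$

*Proof.* Every load is at most $U=2NC$. Put $R=U\lceil\log2N\rceil$ and $w_1\equiv1$. In round $\tau$, use the prices
$$\phi_\tau(\xi)=\frac{w_\tau(\xi)}{2\|w_\tau\|_1}+\frac1{2N},\qquad\text{and then set}\qquad w_{\tau+1}(\xi)=w_\tau(\xi)\Big(1+\frac{\lceil\ell_\tau(\xi)\rceil}{U}\Big).$$
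We have $\sum_\xi w_\tau(\xi)\lceil\ell_\tau(\xi)\rceil\le(2C+1)\|w_\tau\|_1$, so $\|w_{R+1}\|_1\le Ne^{3CR/U}$. Since $1+z\ge2^z$ on $[0,1]$, we also have $w_{R+1}(\xi)\ge2^{\sum_\tau\ell_\tau(\xi)/U}$. Taking logarithms, the average load of $\xi$ is at most $1+3C\log e\le6C$. ∎

## 3 Fault-Tolerant Approximate Distance Labels

In this section we prove Theorem 1.3. Assume $m\ge1$. Let $\gamma=\Theta(\log n)$ be an integer with a sufficiently large hidden constant, and put
$$\Delta=\lceil(4m)^{1/k}\rceil,\qquad\theta_i=\frac{\Delta^i}{4m}\quad(0\le i\le k),\qquad C=16k^2\omega^2\Delta.$$
Prices are placed on the edges. Every edge has price greater than $\theta_0$, and every path has price at most $1\le\theta_k$.

### 3.1 The Labeling Algorithm

We carry out the following construction separately for each scale $\rho$.

**Layouts.** The *layout* for a price vector $\phi$ has trees of levels $0,\dots,k$. The trees of level $0$ are the single vertices. For $i\ge1$, the trees of level $i$ form a tree cover of radius $2$ for the edge lengths
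$$\mu_i(e)=\frac{|e|}{\rho}+\frac{\phi(e)}{\theta_i}.$$
Thus a segment of level $i$ has length at most $4k\rho$ and price at most $4k\theta_i$.

A *junction* of level $i<k$ is a pair $J=(T,T')$ of trees of levels $i$ and $i+1$ such that $V(J):=V(T)\cap V(T')$ is nonempty. Fix an arbitrary vertex $p\in V(J)$. The *link* of $J$ consists of the two segments $\pi(p,T)$ and $\pi(p,T')$. It joins the roots of $T$ and $T'$. Its length is at most $8k\rho$, and its price is at most $8k\theta_{i+1}$.

For an edge $e$ and a junction $J$ of level $i$, define the *charge*
$$c(e,J)=\begin{cases}\phi(e)/\theta_i&\text{if $e$ has an endpoint in }V(J),\\0&\text{otherwise.}\end{cases}$$
The *load* of an edge $a$ is the total charge of the links that use it:
$$\ell(a)=\sum_{J:\ a\in\mathrm{link}(J)}\ \sum_{e\in E}c(e,J).$$

**Claim 3.1.** $\sum_a\phi(a)\ell(a)\le C$.

*Proof.* The sum equals $\sum_J\sum_ec(e,J)\,\phi(\mathrm{link}(J))$. An edge has an endpoint in at most $2\omega^2$ junctions of each level. So level $i$ contributes at most
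$$2\omega^2\cdot\sum_e\frac{\phi(e)}{\theta_i}\cdot8k\theta_{i+1}=16k\omega^2\Delta.$$
There are $k$ levels of junctions. ∎

By Lemma 2.3, we obtain a list of $R=\mathrm{poly}(n)$ layouts in which every edge has average load at most $6C$. The construction so far is deterministic. We now sample from this list in two ways.

**Active Layouts.** Choose $\gamma$ layouts from the list, uniformly and independently, and call them *active*. Let $\mathcal T$ consist of the trees of the active layouts of all scales. For a vertex $v$, let $\mathsf{Core}(v)$ contain the descriptions of both segments of $\mathrm{link}(J)$, for every junction $J$ of an active layout with $v\in V(J)$.

**Alarm Lists.** Consider every layout in the list, active or not, every junction $J$ of that layout, and every edge $e$. Independently, with probability
$$\min\{1,\ \gamma\,c(e,J)/R\},$$
let $e$ *register* with $J$. When it does, add $e$ to the list $\mathsf{Alarm}(a)$ of every edge $a$ on $\mathrm{link}(J)$.

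At one scale, the number of additions to $\mathsf{Alarm}(a)$ is a sum of independent indicators with mean at most $6\gamma C$. By the Chernoff bound, with high probability it is at most $36\gamma C$ for all edges and scales. We drop any additions beyond this number, and count their occurrence as a failure of the construction.

**The Final Labels.** The label of a vertex $v$ consists of its identifier and $\mathsf{Core}(v)$. The label of an edge $a$ contains:

1. the identifier and the footprint of $a$;
2. for every $e=(u,v)\in\mathsf{Alarm}(a)$, the endpoints, length and port numbers of $e$, together with $\mathsf{Core}(u)$ and $\mathsf{Core}(v)$.

A footprint has $\widetilde O(\omega)$ bits, a core has $\widetilde O(\omega^2)$ bits, and an alarm list has $\widetilde O(\omega^2\Delta)$ entries. So each label has $\widetilde O(\omega^4\Delta)=\widetilde O(n^{6/k})$ bits.

### 3.2 The Decoding Algorithm

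Write $\mathsf{Alarm}(F)=\bigcup_{a\in F}\mathsf{Alarm}(a)$. The labels of $s,t,F$ contain the cores of $s$, of $t$, and of all endpoints of edges in $\mathsf{Alarm}(F)$. The decoder builds a weighted graph $H$ with two kinds of edges:

1. the edges of $\mathsf{Alarm}(F)\setminus F$;
2. for each segment that is described in these cores and avoids $F$, an edge of the same length between its ends.

It returns $\delta=\mathrm{dist}_H(s,t)$. By Fact 2.2 and Dijkstra's algorithm, this takes time near-linear in the total length of the labels. Every edge of $H$ represents a path of the same length in $G\setminus F$. Hence $\delta\ge\mathrm{dist}_{G\setminus F}(s,t)$ always holds.

### 3.3 Analysis

**Lemma 3.2.** *Fix $F\subseteq E$, a scale $\rho$, and a path $Q$ between distinct vertices $x,y$ with $|Q|\le\rho$. With probability at least $1-e^{-\gamma/2}$, one of the following holds.*

*(a) Some edge of $Q$ registers with a junction whose link meets $F$.*

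*(b) The segments in $\mathsf{Core}(x)\cup\mathsf{Core}(y)$ that avoid $F$ can be concatenated into an $x$–$y$ walk of length at most $16k^2\rho$.*

*Proof.* We first define a substitute for $Q$ in each of the $R$ layouts of scale $\rho$. Let $\phi$ be the price vector of the layout. Let $j$ be the least index with $\phi(Q)\le\theta_j$, so $1\le j\le k$. For $0\le i\le j$, let $Q_i$ be the longest prefix of $Q$, starting at $x$, whose price is at most $\theta_i$. Then
$$\{x\}=Q_0\subseteq Q_1\subseteq\dots\subseteq Q_j=Q.$$

Let $T_0=\{x\}$. For $i\ge1$ we have $\mu_i(Q_i)\le2$, so some tree $T_i$ of level $i$ contains all vertices of $Q_i$. For $i<j$, the pair $J_i=(T_i,T_{i+1})$ is therefore a junction with $x\in V(Q_i)\subseteq V(J_i)$. The links of $J_0,\dots,J_{j-1}$ form a walk from $x$ to the root of $T_j$.

For $i<j$, the prefix $Q_i$ is not all of $Q$. Its edges, together with the next edge of $Q$, have total price greater than $\theta_i$. Each of these edges has an endpoint in $V(J_i)$. Hence
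$$\sum_{e\in Q}c(e,J_i)\ge1.\tag{1}$$

Repeat this construction from $y$, using the same last tree $T_j$. The two walks together form the *substitute*, an $x$–$y$ walk of at most $2k$ links and length at most $16k^2\rho$. Each of its junctions contains $x$ or $y$, and satisfies (1). Call the layout *blocked* if its substitute meets $F$. This does not depend on any random choice.

Suppose that at most half of the layouts are blocked. Then some active layout is not blocked, except with probability $2^{-\gamma}$. This gives (b).

Suppose instead that more than half are blocked. In each blocked layout, choose one junction of the substitute whose link meets $F$. Consider the registrations of the edges of $Q$ with the chosen junctions. If one of them has probability $1$, then (a) holds. Otherwise, by (1), their probabilities sum to at least $(R/2)\cdot\gamma/R=\gamma/2$. They are independent, so the probability that none occurs is at most $e^{-\gamma/2}$. ∎

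*Proof of Theorem 1.3.* It remains to bound $\delta$ when $s\ne t$ are connected in $G\setminus F$. Fix a shortest $s$–$t$ path $P$ in $G\setminus F$. Apply Lemma 3.2 to each of the at most $n^2$ nontrivial subpaths $Q$ of $P$, at the scale $\rho\in[|Q|,2|Q|)$. With high probability, its conclusion holds for all of them and no alarm entry is dropped.

The edges of $P$ that lie in $\mathsf{Alarm}(F)$ belong to $H$. Delete them from $P$, and let $Q$ be a remaining maximal subpath with at least one edge. Each end of $Q$ is $s$, $t$, or an endpoint of a deleted edge, so the decoder has its core. Alternative (a) fails for $Q$, so (b) holds. The ends of $Q$ are therefore within distance $32k^2|Q|$ in $H$. Summing along $P$ gives $\delta\le32k^2|P|$. ∎

## 4 Compact Routing Schemes

### 4.1 Forbidden-Set Routing (Known Faults)

**Theorem 4.1.** *For every integer $k\ge1$, there is a randomized forbidden-set routing scheme for any number of edge faults, with tables and labels of $\widetilde O(n^{1/k})$ bits and headers of $\widetilde O((|F|+1)n^{1/k})$ bits. For each fixed query, it has stretch $O(k^2)$ with high probability.*

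*Proof.* Each vertex stores its label from Section 3 and its table from Fact 2.2. The source runs the decoder and writes a shortest $s$–$t$ path of $H$ in the header. Each edge of this path is either an edge of $G$ with its port numbers, or a segment with its description. ∎

### 4.2 Fault-Tolerant Routing (Unknown Faults)

From now on, $F$ is a set of at most $f$ elements. Let $N=n+m$; we may assume $f\le N$. The source plans each attempt using the following lemma.

**Lemma 4.2.** *For some $\Lambda=\mathrm{poly}(f,\log n)\cdot n^{O(1/k)}$, a randomized polynomial-time algorithm computes:*

- *a family $\mathcal T$ of rooted trees in which each vertex appears at most $\Lambda$ times;*
- *for each element, a list of at most $\Lambda$ segments of these trees.*

*With high probability, the following holds for all $F$ with $|F|\le f$ and all $s,t$ connected in $G\setminus F$. The segments in the lists of $F\cup\{s,t\}$ that avoid $F$ can be concatenated into an $s$–$t$ walk of length at most $40k\cdot\mathrm{dist}_{G\setminus F}(s,t)$.*

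In this subsection we redefine the parameters as
$$\Delta=\lceil(16kN)^{1/k}\rceil,\qquad\theta_i=\frac{\Delta^i}{16kN},\qquad\beta=\lceil\ln16k\rceil,$$
$$C=48\beta k^3\omega\Delta,\qquad B=48fC,\qquad M=(32k)^2fB.$$
Let $L\le k$ be the least index with $\theta_L\ge1$.

The construction consists of independent *trials*. We describe one trial at scale $\rho$. It begins by declaring each element *safe* independently with probability $1/(2f)$. Given a price vector $\phi$ on the $N$ elements, let $\psi$ equal $0$ on the safe elements and $\phi$ on the others. The $\psi$-price of a path counts both its vertices and its edges. Since $6k\theta_0<1/(2N)$,
$$\text{a set of $\psi$-price at most }6k\theta_0\text{ contains only safe elements.}\tag{2}$$
The layout for $\phi$ consists of the following objects.

**Regions.** For $0\le j\le L$, compute a tree cover of radius $3$ in which the edge $e=(u,v)$ has length
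$$\frac{|e|}\rho+\frac{\psi(u)+\psi(e)+\psi(v)}{\theta_j}.$$
Its trees with at least one edge are the *regions* of level $j$. Their segments have length at most $6k\rho$ and $\psi$-price at most $6k\theta_j$.

**Candidates.** For each $1\le i\le L$, draw $\lceil\beta/\theta_{i-1}\rceil$ independent elements from $\phi$. Let $Z_i$ consist of the vertices, and the endpoints of the edges, drawn at levels $i,\dots,L$. Then $Z_1\supseteq\dots\supseteq Z_L$ and $|Z_i|\le8\beta/\theta_{i-1}$.

**Anchors.** Fix a region $T$ of level $j\ge1$. The definitions in this paragraph and the next two are made separately for each region. For $0\le i<j$, let $d_i$ be the directed distance in $G[V(T)]$ in which crossing $e$ from $u$ to $v$ costs
$$\frac{|e|}\rho+\frac{\psi(u)+\psi(e)}{\theta_i}.$$
The price of the last vertex of a path is thus not counted. Put $A_j=Z_j\cap V(T)$. For $i=j-1,\dots,0$, proceed as follows.

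- For $v\in V(T)$, order the vertices $z\in A_{i+1}$ with $d_i(v,z)\le4$ by distance, breaking ties by identifier. Let $N_i(v)$ consist of the first $M$ of them, or of all of them if there are fewer.
- If $i\ge1$, put $A_i=A_{i+1}\cup\{u\in Z_i\cap V(T):|N_i(u)|=M\}$.

The vertices of $A_1$ are the *anchors*. The *rank* of an anchor $u$ is the largest $i$ with $u\in A_i$.

**Basins.** The sets $N_i$ have the usual vicinity property [ABLP90]: if $z\in N_i(v)$ and $v'$ lies on a $d_i$-shortest path from $v$ to $z$, then $z\in N_i(v')$. Indeed, by the triangle inequality, any vertex that precedes $z$ in the order of $v'$ also precedes it in the order of $v$.

Therefore $\{v:z\in N_i(v)\}$ is the vertex set of a tree of $d_i$-shortest paths into $z$. We call this tree a *basin*, and root it at $z$. We write $\pi_i(v,z)$ for its segment from $v$. This segment has length at most $4\rho$. Without $z$, it has $\psi$-price at most $4\theta_i$.

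**Steps and Climbs.** An anchor $u$ of rank $i<j$ will choose a uniformly random *successor* $z\in N_i(u)$, which has a higher rank. Its *step* is $\pi_i(u,z)$ without the last vertex. The step of an anchor $u$ of rank $j$ is $\pi(u,T)$. In both cases the step contains $u$. Following successors from an anchor gives its *climb*, a walk to the root of $T$ made of at most $k$ steps.

**Loads.** Safe elements have load $0$. Any other element $\xi$ has load
$$\ell(\xi)=\sum_T\ \sum_{u\text{ anchor of }T}\Pr[\xi\text{ lies on the step of $u$ in }T],$$
where the probability is over the choice of the successor.

A step of rank $i$ has $\psi$-price at most $6k\theta_i$ and starts in $Z_i$. A vertex lies in at most $k\omega$ regions of positive level. Hence
$$\sum_\xi\phi(\xi)\ell(\xi)\le\sum_{i=1}^L|Z_i|\cdot k\omega\cdot6k\theta_i\le C.$$

**The Output of a Trial.** Apply Lemma 2.3, drawing fresh candidates in each call. Keep one of the $R$ layouts, chosen uniformly at random. Then draw all successors in it independently. The trees of the trial are the regions and basins of this layout.

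An element $\xi$ *threatens* an anchor of a region if it lies on that anchor's step with probability greater than $1/(32kf)$. The list $\mathsf{Alarm}(\xi)$ now consists of vertices. It contains:

1. the sets $N_i(v)$, over all regions and all $i$, where $v$ is $\xi$ or an endpoint of $\xi$;
2. all anchors that $\xi$ threatens, provided that $\xi$ is not safe and $\ell(\xi)\le B$.

The second item contributes at most $32kfB$ vertices.

For every region $T$ containing a vertex $x$, the list $\mathsf{Core}(x)$ contains $\pi(x,T)$. For every $i$ and every $z\in N_i(x)$, it also contains $\pi_i(x,z)$ and the segments of the climb from $z$. The sizes of all these lists, and the number of trees containing a vertex, are $\mathrm{poly}(f,k,\omega,\Delta)$.

**Claim 4.3.** *Fix $F$ with $|F|\le f$ and a path $Q$ in $G\setminus F$ between distinct vertices $x,y$, with $|Q|\le\rho$. With probability at least $1/(64f^4)$, a trial satisfies one of the following.*

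*(a) An inner vertex of $Q$ lies in $\mathsf{Alarm}(F)$.*

*(b) The segments in $\mathsf{Core}(x)\cup\mathsf{Core}(y)$ that avoid $F$ can be concatenated into an $x$–$y$ walk of length at most $20k\rho$.*

*Proof.* With probability at least $(2f)^{-4}/2$, the vertices $x,y$ and the first and last edges of $Q$ are safe, while no element of $F$ is safe. Fix such a safe set. We show that the trial then succeeds with probability at least $1/2$.

In the chosen layout, let $j$ be the least index with $\psi(Q)\le\theta_j$. In the lengths used for level $j$, the path $Q$ has length at most $3$. So some region $T$ of level $j$ contains all its vertices. If $j=0$, then $\pi(x,T)$ and $\pi(y,T)$ avoid $F$ by (2), and (b) holds. We now treat layouts with $j\ge1$.

*Two likely events.* The first event is that $\sum_{\xi\in F}\ell(\xi)\le B$. The expectation of this sum is at most $6fC$, so the event fails with probability at most $1/8$.

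The second event is that, for every $1\le i\le j$:

> (3) $Q$ has an inner vertex in $Z_i$. If $w_i$ is the first such vertex, counting from $x$, then the elements of $Q$ strictly before $w_i$ have $\psi$-price at most $\theta_{i-1}$.

We also require the same counting from $y$. To bound the probability, view $Q$ as a sequence of elements, and take its shortest prefix of $\psi$-price greater than $\theta_{i-1}$. Except with probability $e^{-\beta}$, an element of this prefix that is not safe is drawn at level $i$. That element is an inner vertex of $Q$, or an edge between two inner vertices. This gives (3). So the second event fails with probability at most $2ke^{-\beta}\le1/8$.

Assume that both events hold and that (a) fails. None of this depends on the successors drawn. Call an anchor of $T$ *bad* if some element of $F$ threatens it. By the first event, there are at most $32kfB=M/(32k)$ bad anchors, and all of them lie in $\mathsf{Alarm}(F)$. A faulty anchor is bad, since it lies on its own step.

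*Reaching an anchor.* We find an index $i'$ and an anchor $z\in N_{i'}(x)$ such that $z$ is not bad and $\pi_{i'}(x,z)$ avoids $F$. Since $w_j\in A_j$, there is a least index $i\ge1$ with $w_i\in A_i$. By (3), $d_{i-1}(x,w_i)\le2$.

Suppose first that $w_i\in N_{i-1}(x)$. Every vertex $v$ on $\pi_{i-1}(x,w_i)$ has $w_i\in N_{i-1}(v)$. A fault on this segment would therefore put $w_i$ in $\mathsf{Alarm}(F)$. The same would happen if $w_i$ were bad. Since (a) fails, we can take $z=w_i$.

Suppose next that $w_i\notin N_{i-1}(x)$. Then $N_{i-1}(x)$ consists of $M$ vertices of $A_i$, all within $d_{i-1}$-distance $2$ from $x$. We claim that $i=1$. If $i\ge2$, then $w_{i-1}\notin A_{i-1}$ by the choice of $i$. In particular $w_{i-1}\ne w_i$, so $w_{i-1}$ strictly precedes $w_i$. By (3) for $w_i$, we get $d_{i-1}(w_{i-1},x)\le2$. The $M$ vertices of $N_{i-1}(x)$ are then within distance $4$ from $w_{i-1}$. This puts $w_{i-1}$ in $A_{i-1}$, a contradiction.

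So $|N_0(x)|=M$, and some $z\in N_0(x)$ is not bad. This $z$ is not faulty, and the rest of $\pi_0(x,z)$ is safe by (2).

*Climbing.* Ranks increase along the climb from $z$, so each step uses a fresh random choice. From an anchor that is not bad, the step meets $F$ with probability at most $f/(32kf)=1/(32k)$. Its successor is bad with probability at most $1/(32k)$. Hence the climb from $z$ meets $F$ with probability at most $1/16$.

The walk from $x$ to the root of $T$ uses at most $k$ basin segments and one segment of $T$. Its length is at most $4k\rho+6k\rho=10k\rho$. The same argument applies to $y$, with the same region $T$, and gives (b). The total failure probability is at most $1/8+1/8+2/16<1/2$. ∎

*Proof of Lemma 4.2.* Run $\Theta(f^5\log n)$ independent trials at each scale. Take the unions of their trees, alarm lists and cores. The list of an element $\xi$ consists of $\mathsf{Core}(v)$ for all $v\in\mathsf{Alarm}(\xi)$, and also of $\mathsf{Core}(\xi)$ if $\xi$ is a vertex. The size bounds follow.

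For each query $(s,t,F)$, fix a shortest path $P$ in $G\setminus F$. There are $n^{O(f)}$ pairs consisting of a query and a nontrivial subpath $Q$ of its path. With high probability, for each such pair, some trial at the scale $\rho\in[|Q|,2|Q|)$ satisfies the conclusion of Claim 4.3.

Now split $P$ at its vertices in $\mathsf{Alarm}(F)$. Alternative (a) fails for each resulting subpath $Q$, and the cores of its ends appear in the lists of $F\cup\{s,t\}$. By (b), we can replace $Q$ by a walk of length at most $40k|Q|$. ∎

We now turn Lemma 4.2 into a routing scheme.

**The Routing Labels and Tables.** The label of an element consists of its identifier, its footprint, and the descriptions of the segments in its list. The *record* of a vertex consists of its own label and the labels of its at most $\Lambda$ parent edges in $\mathcal T$. Every vertex stores its table from Fact 2.2, its own record, and the records of its parents.

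A vertex $u$ may have too many children to store all their records. Let $a_1,a_2,\dots$ be the distinct neighbors of $u$ that are its children in some tree, sorted by the length of their edge to $u$. If $i\le f$, then $u$ stores the record of $a_i$. Otherwise this record is stored at the *helpers* $a_{i-f},\dots,a_{i-1}$.

The ports from $u$ to the helpers of $a_i$ are kept wherever the port from $u$ to $a_i$ is kept. For a heavy edge this is the table of $u$, and for a light edge it is the description of the segment. A vertex has at most $\Lambda$ parents, so it stores $O(f\Lambda)$ records. All tables and labels therefore have $\mathrm{poly}(f,\log n)\cdot n^{O(1/k)}$ bits.

**The Routing Algorithm.** The header holds the label of $t$, the labels of the set $F'\subseteq F$ of faults discovered so far, and a plan. Initially $F'=\emptyset$. In each *attempt*, $s$ computes a shortest $s$–$t$ concatenation of segments that avoid $F'$ and appear in the labels of $F'\cup\{s,t\}$. The message follows this plan.

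Suppose that the message is at $u$, and the next edge $(u,a)$ or the next vertex $a$ has failed. If $a$ is the parent of $u$ in the current tree, then $u$ holds the label of the fault. Otherwise the label is in the record of $a$. Either $u$ holds this record, or $f$ helpers do.

In the latter case, each of the at most $f-1$ other faults disables at most one of the ports to the helpers. So the message can visit a helper and return, at cost at most $2|(u,a)|$. It then adds the new label to the header and retraces the plan back to $s$, where the next attempt begins.

*Proof of Theorem 1.4.* Assume that the conclusion of Lemma 4.2 holds, and put $d=\mathrm{dist}_{G\setminus F}(s,t)$. That conclusion covers every $F'\subseteq F$, and $\mathrm{dist}_{G\setminus F'}(s,t)\le d$. So every plan has length at most $40kd$.

A failed attempt costs at most twice the length of its plan. This includes the visit to a helper, since the edge $(u,a)$ belongs to the plan and is not traversed. Each failed attempt discovers a new fault. The total length is therefore at most $40k(2|F|+1)d$.

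The header contains at most $f+1$ labels and a plan that uses each listed segment at most once. So it obeys the same size bound as the tables. ∎

### 4.3 Lower Bound

We prove Theorem 1.5. The assumption $n^{1/k}\ge f+\log n$ implies $f\le n$ and $k\le\log n$. By choosing $c$ small, we may assume that $n$ is large.

For $k<612$, the $\Omega(f)$ example of [DP21] suffices. Join $s$ and $t$ by $\min\{f,\lfloor n/4\rfloor\}+1$ internally disjoint paths of three edges. On all paths but a random one, let the last edge, or the last inner vertex, fail. With probability at least $1/2$, the message must enter more than half of the paths.

Assume from now on that $k\ge612$, and put
$$b=\lceil n^{1/k}\rceil,\qquad g=\lfloor k/34\rfloor,\qquad h=\Big\lfloor\frac{(g-2)(f+1)}{32}\Big\rfloor,\qquad D=4000(f+1)bh.$$
Then $h\ge1$ and $h=\Omega(fk)$. Since $b\ge\max\{f+1,k\}$, we also have $D\le4000b^4\le b^{16}$. We will find a query of distance $2$ that is delivered within $h$ steps with probability at most $1/2$.

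**The Network.** By the theorem of Erdős and Sachs [ES63], there is a $D$-regular graph of girth at least $g$ on $\nu\le D^g$ vertices. Let $\Gamma$ be its bipartite double cover. It is $D$-regular, has girth at least $g$, and has $\nu$ vertices on each side.

Replace each right vertex $t$ by a star with center $t$ and $f+1$ leaves, called the *gates* of $t$. Fix the port numbers inside the stars, and give each gate $D/(f+1)$ further ports. Every vertex of $\Gamma$ now has $D$ ports available for its edges, which we call its *slots*. Assign its edges to its slots by a uniformly random bijection, independently for all vertices. The resulting network $G$ has $(f+3)\nu\le b^{17g}\le n$ vertices, where we used $b\le n^{2/k}$.

Each edge $e=(s,t)$ of $\Gamma$, with $s$ on the left, defines a query. The gate of $t$ to which $e$ is attached is *open*. The faults are the other $f$ gates of $t$ or, for edge faults, the edges from these gates to $t$. The distance from $s$ to $t$ remains $2$.

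**Blind Runs.** Fix the random choices of the scheme. Fix also an arbitrary assignment $\sigma$ of tables and labels, chosen independently of the slots. There are at most $2^q$ such assignments, where $q=2(f+3)\nu(b+1)$.

The *blind run* for $e=(s,t)$ executes the routing algorithm with $\sigma$ for at most $h$ steps. It reports *all* $f+1$ gates of $t$, or all their edges to $t$, as faulty. The only exception is that $s$ sees no fault. The run stops if it crosses $e$ or attempts an illegal move.

The run *touches* a gate of $t$ when it visits a vertex other than $s$ that is adjacent to that gate. Call $e$ *lucky* if its blind run crosses $e$ or touches the open gate. Until one of these happens, the real run and the blind run coincide, and neither reaches $t$. So if the real run with $\sigma$ delivers within $h$ steps, then $e$ is lucky.

**Claim 4.4.** *A blind run that does not cross $e$ touches at most $h/(g-2)$ gates.*

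*Proof.* Suppose that a visit to $s''$ touches a new gate. Let $s'$ be the last $\Gamma$-neighbor of $t$ visited before it. Such a vertex exists because the run starts at $s$, and $s'\ne s''$ because the gate is new.

If the run used a gate of $t$ between these two visits, then it went directly from $s'$ to that gate and on to $s''$, since it never reaches the center. For $s'\ne s$, the gate would already have been touched. For $s'=s$, the run would have crossed $e$. Both are impossible.

So this part of the run projects to a walk in $\Gamma\setminus\{t\}$ between two distinct neighbors of $t$. By the girth bound, it has at least $g-2$ steps. These parts are disjoint for different gates. ∎

**Claim 4.5.** *Let $p(\sigma,G)$ be the fraction of edges of $\Gamma$ that are lucky. For every fixed $\sigma$, we have $\mathbb E_G[p(\sigma,G)^q]\le4^{-q}$.*

*Proof.* The expectation is the probability that $q$ independent uniform edges are all lucky. Perform their blind runs in order, revealing the slots only when needed. To *expose* an edge is to reveal its slots at both ends.

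During the run for $e=(s,t)$, expose each edge of $\Gamma$ that is crossed. On visiting a $\Gamma$-neighbor $s'\ne s$ of $t$, also expose $(s',t)$. At the end of the run, expose $e$. This information determines the run and whether $e$ is lucky. At all times, the unexposed edges at each vertex are assigned uniformly to its unexposed slots.

One run exposes at most $2h+1\le3h$ edges. So before any run, the number of exposed edges is
$$X\le3hq\le24(f+1)bh\nu.$$
Condition on the earlier runs. The next edge $e=(s,t)$ can be lucky in only three ways.

1. *The edge $e$ is already exposed, or $s$ or $t$ has more than $D/4$ exposed edges.* Each side has at most $4X/D$ such vertices. So this has probability at most $9X/(\nu D)<1/16$. If it does not happen, both $s$ and $t$ keep at least $D/2$ unexposed slots throughout the run.
2. *The first case does not occur, and the run crosses $e$.* A given unexposed slot holds $e$ with probability at most $2/D$. So this has probability at most $2h/D<1/16$.
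3. *Neither case occurs, and the open gate is touched.* At the end of the run, the slot of $e$ at $t$ is uniform among at least $D/2$ slots. Each gate has $D/(f+1)$ slots. By Claim 4.4, this has probability at most $\frac{h}{g-2}\cdot\frac2{f+1}\le1/16$.

Each edge is thus lucky with conditional probability less than $1/4$. ∎

*Proof of Theorem 1.5.* Let $\sigma_G$ be the assignment that the scheme actually computes for $G$. By Jensen's inequality and Claim 4.5,
$$\big(\mathbb E_G[p(\sigma_G,G)]\big)^q\le\mathbb E_G[p(\sigma_G,G)^q]\le\sum_\sigma\mathbb E_G[p(\sigma,G)^q]\le2^q\cdot4^{-q}.$$
So a random query on a random network is delivered within $h$ steps with probability at most $1/2$. This holds for every outcome of the random choices of the scheme. By averaging, some fixed network and query are delivered within $h$ steps with probability at most $1/2$ over those choices. The distance is $2$ and $h=\Omega(fk)$, which proves the theorem. ∎
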